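\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\wk}{\mathrm{wk}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[The non-abelian idempotent theorem]{A nearly quadratic exponent in the non-abelian idempotent theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $G$ is a finite group and $f:G\rightarrow\Z$ has algebra norm at most $M$. We show that $f$ is a signed sum of
\[
\exp(O(M^2\log^2 2M))
\]
indicator functions of cosets. The best previous bound was $\exp(O(M^4))$, and no bound better than $\exp(O(M))$ is possible. The proof applies to the Fourier--Stieltjes algebra of any locally compact group, and gives the same improvement for idempotent Schur multipliers. We also obtain an exponent which is linear in $M$, up to logarithms, when the translates of $f$ span a space of dimension quasi-polynomial in $M$.
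\end{abstract}

\maketitle

\section{Introduction}

Suppose that $G$ is a finite group and $f$ is a function on $G$. The \emph{algebra norm} $\|f\|_{A(G)}$ is the sum of the singular values of convolution by $f$ on $L^2(\mu_G)$, where $\mu_G$ is Haar probability measure. We shall use an equivalent description, due to Eymard \cite{eym}, which makes sense on any locally compact group:
\[
\|f\|_{B(G)}:=\min\{\|w\|\|\xi\| : f(x)=\langle\pi(x)w,\xi\rangle\text{ for all }x\in G\},
\]
with $\pi$ ranging over strongly continuous unitary representations. The functions having such an expression form the Fourier--Stieltjes algebra $B(G)$, and for finite $G$ the two norms agree.

The indicator function of a coset of an open subgroup has norm $1$. The idempotent theorem, proved by Cohen \cite{coh} for abelian groups and by Host \cite{hos} in general, says that every integer-valued $f\in B(G)$ can be written as
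\begin{equation}\label{eqn.rep}
f=\sum_{i=1}^L\sigma_i1_{x_iH_i}
\end{equation}
with $H_i\leq G$ open, $x_i\in G$ and $\sigma_i\in\{-1,1\}$. Our concern is the size of $L$ when $f$ has norm at most $M$.

Green and Sanders \cite{gs} showed that $L$ can be taken doubly exponential in $O(M^4)$ for abelian groups. Sanders later reduced this to $\exp(M^{4+o(1)})$ for finite abelian groups \cite{san20}, and to $\exp(M^{3+o(1)})$ for $\mathbb{F}_2^n$ \cite{san19}. For arbitrary finite groups the first bound, which is triply tower in $O(M^2)$, is the main theorem of \cite{san11}; a triply exponential one is in \cite{san21}. Recently Beke, Goh, Hatami, Jaffe and Naylor \cite{bghjn} proved an analogue of the idempotent theorem for matrices, and Carenini used their key lemma to obtain the following, which is the best bound we know of.

\begin{theorem}[{\cite{car}; see also \cite[Theorem 4.1]{bghjn}}]\label{thm.car}
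Suppose that $G$ is a finite group and $f:G\rightarrow\Z$ has $\|f\|_{A(G)}\leq M$. Then \eqref{eqn.rep} holds with $L\leq\exp(O(M^4))$.
\end{theorem}

Carenini's work also covers locally compact groups. We shall essentially halve the power of $M$.

\begin{theorem}\label{thm.main}
Suppose that $G$ is a locally compact group, $M\geq1$, and $f:G\rightarrow\Z$ has $\|f\|_{B(G)}\leq M$. Then \eqref{eqn.rep} holds with
\[
L\leq\exp(O(M^2\log^22M)),
\]
and with at most $8M^2$ distinct subgroups among the $H_i$.
\end{theorem}

This improves on the abelian bounds above as well. The order $M^2$ for the number of subgroups was already available, and an example of Naylor shows that it is needed; see \cite[\S4]{bghjn} and \cite{san21}.

An interval of length $N$ in a much larger group $\Z/p\Z$ has norm $O(\log N)$ and needs $N$ cosets, so the best one could hope for is $L\leq\exp(O(M))$. We do not prove this. It would contain Littlewood's conjecture modulo a prime, for which see \cite{gk}. For sets of density bounded away from $0$ and $1$ the lower bound known in that problem is $(\log p)^{1/2-o(1)}$, due to Sanders \cite{san07}. Theorem \ref{thm.main} gives this exponent for sets of every size.

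\begin{corollary}\label{cor.modp}
Suppose that $p$ is prime and $A\subset\Z/p\Z$ has $3\leq|A|\leq p/2$. Then
\[
\|1_A\|_{A(\Z/p\Z)}=\Omega\left(\frac{\sqrt{\log|A|}}{\log\log|A|}\right).
\]
\end{corollary}

Most of our argument does not involve the group, and it also improves the bound $\exp(O(M^4))$ in the main theorem of \cite{bghjn}. A $\{0,1\}$-matrix is \emph{blocky} if its support is a union of rectangles no two of which share a row or a column.

\begin{theorem}\label{thm.mat}
Suppose that $M\geq1$ and $A$ is a finite integer matrix with $A(x,y)=\langle w_x,\xi_y\rangle$, where the $w_x$ and $\xi_y$ are vectors in a Hilbert space with $\|w_x\|\leq1$ and $\|\xi_y\|\leq M$. Then $A$ is a signed sum of at most $\exp(O(M^2\log^22M))$ blocky matrices.
\end{theorem}

Finally, a separate and much shorter argument gives a linear exponent at the price of a dependence on rank.

\begin{theorem}\label{thm.rank}
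Suppose that $G$ is a finite group, $f:G\rightarrow\Z$ has $\|f\|_{A(G)}\leq M$, and the matrix $(f(y^{-1}x))_{x,y\in G}$ has rank $n\geq1$. Then \eqref{eqn.rep} holds with $L\leq\exp(O(M\log^22n))$.
\end{theorem}

\section{An overview of the paper}\label{sec.over}

A real function $u$ is \emph{$\epsilon$-almost integer-valued}, for $\epsilon<1/2$, if $\|u-u_\Z\|_\infty\leq\epsilon$ for some integer-valued $u_\Z$, which we call its \emph{rounding}. Induction over such functions goes back to \cite{gs}. We use it in the form given in \cite{bghjn} and \cite{car}, which builds on work of Goh and Hatami \cite{gh} and runs as follows.

If $u_\Z$ is supported on few cosets of its stabiliser then there is nothing to do. Otherwise there are many translates of $u$, with distinct roundings, which are all large at one point. At the cost of a factor $\eta^{-O(M^2)}$ in their number one can pass to a subfamily whose roundings agree, at any given point, with probability $1-\eta$. The average $\bar u$ of the subfamily is then almost integer-valued, and a suitable translate of $u$ is the sum of $\bar u$ and a remainder, both of smaller norm. There are $O(M^2)$ generations of this splitting, and the error may double in each. One therefore takes $\eta=\exp(-O(M^2))$, and the product of the two exponents is the $M^4$ in Theorem \ref{thm.car}.

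The induction really does need exponentially small errors. By a construction of M\'ela \cite{mel}, the indicator function of an arbitrarily large dissociated set can be approximated to within $\epsilon$ by a function of norm $O(\log\epsilon^{-1})$. Our observation is that $\eta$ need not be as small as $\epsilon$. We average with $\eta=\exp(-O(\log^2M))$, and then repair the average by a perturbation of tiny norm. There are three steps.

\begin{enumerate}
\item \emph{(Products)} In \S\ref{sec.alg} we place $f$ in a Hilbert space of functions which is also an algebra under pointwise multiplication.
\item \emph{(Squaring)} Take two random members of the subfamily and let $D$ be their difference. Suppose for the moment that $D$ takes values in $\{-1,0,1\}$, so that $a=D^2$ is idempotent. The random functions which are small in every fixed direction of the Hilbert space behave like an ideal, and $a$ is pointwise close to this ideal because it is rarely non-zero. The identity $a=a^2$ lets us square the pointwise error while enlarging the ideal by only a factor $M^{O(1)}$. After $O(\log M)$ steps the error is $\exp(-M^{7})$, say. This is in the spirit of the classical lifting of idempotents by Newton's method. The squaring step is in \S\ref{sec.sq}, and general integer values are handled in \S\ref{sec.sparse}.
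\item \emph{(Rounding)} In \S\ref{sec.round} we express an integer close to $\bar u(x)$ as a winding number. The formula differs from $\bar u$ only by terms which the previous step controls, and this provides the perturbation.
\end{enumerate}

The resulting decomposition is recorded in \S\ref{sec.split} and iterated in \S\ref{sec.pmt}. Theorem \ref{thm.rank} is proved in \S\ref{sec.rank}, which can be read independently.

We fix some parameters for \S\S\ref{sec.sq}--\ref{sec.pmt}. The letter $R$ denotes an integer larger than a suitable absolute constant; eventually $R=O(M)$. We put
\[
J:=\lceil7\log_2R\rceil\quad\text{and}\quad N_0:=R^{700JR^2}=\exp(O(R^2\log^2R)),
\]
and call $\epsilon$ \emph{admissible} if $2^{-R^7}\leq\epsilon\leq2^{-R^6}$.

\section{A Hilbert space of functions closed under products}\label{sec.alg}

The construction in this section uses only standard facts about reproducing kernels, which may be found in \cite{aro}.

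\begin{lemma}\label{lem.alg}
Suppose that $X$ is a set and $(w_x)_{x\in X}$ are vectors of norm at most $1$ in a real Hilbert space $E$. Then there is a real Hilbert space $\cH$ of functions on $X$ with the following properties.
\begin{enumerate}
\item For each $x\in X$ there is $\kappa_x\in\cH$ with $\|\kappa_x\|^2\leq1/2$ such that $u(x)=\langle u,\kappa_x\rangle$ for all $u\in\cH$.
\item For each $\xi\in E$ the function $x\mapsto\langle w_x,\xi\rangle$ is in $\cH$ and has norm at most $2\|\xi\|$.
\item There is a contraction from the Hilbert tensor product $\cH\otimes\cH$ to $\cH$ taking $u\otimes v$ to the pointwise product $uv$.
\item If $X$ is a topological group and $w_x=\pi(x)w$ for a strongly continuous orthogonal representation $\pi$, then $\lambda_gu(x):=u(g^{-1}x)$ defines a strongly continuous orthogonal representation on $\cH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\phi(x,y):=\langle w_x,w_y\rangle$ and
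\[
\kappa(x,y):=\tfrac12\left(1-\sqrt{1-\phi(x,y)}\right).
\]
The power series of $\frac12(1-\sqrt{1-z})$ has non-negative coefficients summing to $1/2$, so $\kappa$ is a positive semi-definite kernel by the Schur product theorem. Let $\cH$ be its reproducing kernel Hilbert space, so that the functions $\kappa_x:=\kappa(x,\cdot)$ have dense span and (1) holds.

Suppose that $(e_x)_{x\in X}$ are vectors in some Hilbert space and that the kernel $\kappa(x,y)-\langle e_x,e_y\rangle$ is positive semi-definite. Then $\kappa_x\mapsto e_x$ extends to a contraction, whose adjoint takes a vector $\xi$ to the function $x\mapsto\langle e_x,\xi\rangle$. Since
\[
\kappa=\kappa^2+\tfrac14\phi,
\]
this applies both to $e_x=w_x/2$ and to $e_x=\kappa_x\otimes\kappa_x$. These give (2) and (3).

In the setting of (4) the kernel $\kappa$ is continuous and left invariant. Hence $\kappa_x\mapsto\kappa_{gx}$ extends to an orthogonal map, which is $\lambda_g$. Continuity of $g\mapsto\lambda_gu$ holds for $u=\kappa_x$, and so for all $u$ by density.
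\end{proof}

From now until the end of \S\ref{sec.split}, $\cH$ is a space satisfying (1) and (3), and $\|\cdot\|$ is its norm. In particular $\|u\|_\infty\leq\|u\|$ and $\|uv\|\leq\|u\|\|v\|$.

\section{Random functions and the effect of squaring}\label{sec.sq}

A \emph{random element} of $\cH$ is a map $a$ from a finite probability space to $\cH$. We write $\|a\|_{\max}$ for the largest norm of a value of $a$, and put
\[
\|a\|_{\wk}:=\sup_{\|u\|\leq1}(\E\langle a,u\rangle^2)^{1/2}=\sup_{\E\psi^2\leq1}\|\E[\psi a]\|,
\qquad
\|a\|_{\pt}:=\sup_{x\in X}(\E a(x)^2)^{1/2}.
\]
Here $u\in\cH$, and $\psi$ is a real random variable; the two expressions for $\|a\|_\wk$ are the norms of an operator and of its adjoint. Note that $\|\E a\|\leq\|a\|_\wk$, and that $\|a\|_\pt$ makes sense for any random real function on $X$. For $\tau>0$ define
\[
d_\tau(a):=\inf\{\|a-t\|_\pt:\|t\|_\wk\leq\tau\},
\]
where $t$ runs over random elements of $\cH$ on the same probability space. This is non-increasing in $\tau$, is at most $\|a\|_\pt$, and satisfies
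\begin{equation}\label{eqn.add}
d_{\tau+\tau'}(a+a')\leq d_\tau(a)+d_{\tau'}(a').
\end{equation}
For a non-zero polynomial $Q(z)=\sum_jq_jz^j$ we write $Q^*:=\sum_j|q_j|R^j$.

\begin{lemma}[Ideal property]\label{lem.ideal}
Suppose that $a$ and $b$ are random elements of $\cH$ on the same probability space. Then $\|ab\|_\wk\leq\|a\|_\wk\|b\|_{\max}$. If $\|b\|_{\max}\leq R$ and $Q$ is a non-zero polynomial then
\[
d_{Q^*\tau}(aQ(b))\leq Q^*d_\tau(a)\quad\text{for all }\tau>0.
\]
\end{lemma}

\begin{proof}
Let $(e_n)$ be an orthonormal basis for the span of the values of $b$. By Lemma \ref{lem.alg} (3),
\begin{align*}
\|\E[\psi ab]\|^2\leq\|\E[\psi\,a\otimes b]\|^2&=\sum_n\|\E[\psi\langle b,e_n\rangle a]\|^2\\
&\leq\|a\|_\wk^2\sum_n\E[\psi^2\langle b,e_n\rangle^2]\leq\|a\|_\wk^2\|b\|_{\max}^2\E\psi^2.
\end{align*}
This is the first assertion. It follows that $\|tQ(b)\|_\wk\leq Q^*\|t\|_\wk$ for any $t$. Also $|Q(b(x))|\leq Q^*$, so $\|(a-t)Q(b)\|_\pt\leq Q^*\|a-t\|_\pt$, and the second assertion follows.
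\end{proof}

The next lemma drives the whole argument. The approximant $t$ in the definition of $d_\tau(a)$ may have very large values. The point is that it can be exchanged for an orthogonal projection of $a$, which does not.

\begin{lemma}[Squaring]\label{lem.sq}
Suppose that $a$ is a random element of $\cH$ with $\|a\|_{\max}\leq\beta$, and $\beta,\tau>0$. Then
\[
d_{4\beta\tau}(a^2)\leq\left(\frac{\beta\,d_\tau(a)}{\tau}\right)^2.
\]
\end{lemma}

\begin{proof}
Suppose that $a=t+e$ with $\|t\|_\wk\leq\tau$. Let $C$ be the positive finite rank operator $u\mapsto\E[\langle e,u\rangle e]$, and let $\Pi$ be the orthogonal projection onto the span of its eigenvectors with eigenvalue greater than $\tau^2$. Then $\|(I-\Pi)e\|_\wk\leq\tau$, and for every $x\in X$ we have
\[
\tau^2\|\Pi\kappa_x\|^2\leq\langle C\kappa_x,\kappa_x\rangle=\E e(x)^2\leq\|e\|_\pt^2.
\]
Put $h:=\Pi a$. On the one hand $|h(x)|=|\langle a,\Pi\kappa_x\rangle|\leq\beta\|e\|_\pt/\tau$, so
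\[
\|h^2\|_\pt\leq(\beta\|e\|_\pt/\tau)^2.
\]
On the other hand $a-h=(I-\Pi)t+(I-\Pi)e$ has $\|a-h\|_\wk\leq2\tau$, while $\|a+h\|_{\max}\leq2\beta$. Lemma \ref{lem.ideal} then gives $\|a^2-h^2\|_\wk\leq4\beta\tau$. Take the infimum over $t$.
\end{proof}

\section{Almost integer-valued functions which are rarely large}\label{sec.sparse}

Our functions take integer values as large as $R$, and a single polynomial identity valid on that whole range would have too high a degree to be useful. We use a chain of identities instead. The $k$th has degree $O(k)$, and we can afford it because values larger than $k$ are correspondingly rare.

For $k\geq0$ put
\[
P_k(z):=\frac{2}{(2k+2)!}\prod_{i=0}^k(z^2-i^2)=\binom{z+k+1}{2k+2}+\binom{z+k}{2k+2}
\quad\text{and}\quad\beta_k:=R^{3(k+1)}.
\]
Thus $P_k$ is even, vanishes at the integers of modulus at most $k$, and has $P_k(k+1)=1$.

\begin{lemma}\label{lem.poly}
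The polynomials $P_k$ have the following properties.
\begin{enumerate}
\item If $0\leq k\leq R$ then $P_k^*\leq\beta_k$, and $|P_k(z)-P_k(z')|\leq3\beta_k|z-z'|$ for $z,z'\in[-R,R]$.
\item If $0\leq k<R$ then $P_k=P_k^2+V_kP_{k+1}$ for some polynomial $V_k$ with $V_k^*\leq\beta_k$.
\item If $n$ is an integer with $|n|\leq R$, and $\theta$ is real, then
\[
1-\cos n\theta=\sum_{k=0}^{R-1}c_k(\theta)P_k(n),\quad\text{where }c_k(\theta):=\tfrac12(-1)^k\left(2\sin\tfrac\theta2\right)^{2k+2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\leq R$ we have $P_k^*\leq2(2R^2)^{k+1}/(2k+2)!\leq\beta_k$. On $[-R,R]$ the derivative of $P_k$ has modulus at most $(2k+2)P_k^*/R\leq3\beta_k$. This proves (1).

For (2), write $1-P_k(z)=P_k(k+1)-P_k(z)=(z^2-(k+1)^2)W_k(z)$. Dividing one monomial at a time, and using $k+1\leq R$, we get $W_k^*\leq(k+1)R^{-2}P_k^*$. The identity holds with $V_k:=(2k+3)(2k+4)W_k$, and
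\[
V_k^*\leq\frac{(2k+3)(2k+4)}{(2k+1)!}R^{-2}(2R^2)^{k+1}\leq12R^{-2}(2R^2)^{k+1}\leq\beta_k.
\]

Part (3) is Stirling's interpolation formula. By triangularity, any even function $h$ on $\{-R,\dots,R\}$ with $h(0)=0$ is a linear combination of $P_0,\dots,P_{R-1}$. Write $\Delta h(n):=h(n+1)-2h(n)+h(n-1)$. Since $\Delta P_k=P_{k-1}$ for $k\geq1$ and $\Delta P_0=2$, the coefficient of $P_k$ is $\frac12\Delta^{k+1}h(0)$. Finally, $\Delta$ multiplies $\cos n\theta$ by $-4\sin^2\frac\theta2$.
\end{proof}

\begin{proposition}\label{prop.sparse}
Suppose that $\epsilon$ is admissible and $D$ is a random element of $\cH$ with $\|D\|_{\max}\leq R$, all of whose values are $2\epsilon$-almost integer-valued. Suppose also that
\begin{equation}\label{eqn.tail}
\P\left(|D(x)|\geq k+\tfrac12\right)\leq R^{-70J(k+1)^2}\quad\text{for all }x\in X\text{ and integers }k\geq0.
\end{equation}
Then, with $s_k:=R^{-2J(k+1)(k+2)}$, we have
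\[
d_{s_k}(P_k(D))<2^{R^4}\epsilon\quad\text{for }0\leq k\leq R.
\]
\end{proposition}

\begin{proof}
Put $a_k:=P_k(D)$ and $\delta_k:=d_{s_k}(a_k)$. Since $P_k$ has no constant term, $a_k$ is a random element of $\cH$, and $\|a_k\|_{\max}\leq\beta_k$. If $|D(x)|<k+\frac12$ then $P_k(D_\Z(x))=0$, and so $|a_k(x)|\leq6\beta_k\epsilon$ by Lemma \ref{lem.poly} (1). When $k=R$ this is always the case. Hence
\begin{equation}\label{eqn.start}
\delta_R\leq6\beta_R\epsilon\quad\text{and}\quad\|a_k\|_\pt\leq\beta_k\left(6\epsilon+R^{-35J(k+1)^2}\right).
\end{equation}

Now fix $k<R$. We shall bound $\delta_k$ in terms of $\delta_{k+1}$. Put
\[
\tau_j:=(5\beta_k)^js_{k+1}\quad\text{and}\quad\Gamma:=(\beta_k/s_{k+1})^2.
\]
Since $5\beta_k\leq R^{4(k+1)}$ and $s_k/s_{k+1}=R^{4J(k+2)}$, we have $\tau_J\leq s_k$. Since $(k+2)(k+3)\leq6(k+1)^2$, we also have
\begin{equation}\label{eqn.gam}
\Gamma\beta_k=R^{9(k+1)+4J(k+2)(k+3)}\leq R^{33J(k+1)^2}.
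\end{equation}
By Lemma \ref{lem.poly} (2), $a_k=a_k^2+a_{k+1}V_k(D)$. Apply \eqref{eqn.add}, using Lemma \ref{lem.sq} for the first term and Lemma \ref{lem.ideal} for the second. As $\tau_j\geq s_{k+1}$ this gives
\begin{align*}
d_{\tau_{j+1}}(a_k)&\leq d_{4\beta_k\tau_j}(a_k^2)+d_{\beta_k\tau_j}(a_{k+1}V_k(D))\\
&\leq\Gamma d_{\tau_j}(a_k)^2+\beta_k\delta_{k+1}.
\end{align*}
In terms of $y_j:=2\Gamma d_{\tau_j}(a_k)$ and $\zeta:=4\Gamma\beta_k\delta_{k+1}$ it follows that
\[
y_{j+1}\leq\tfrac12(y_j^2+\zeta)\leq\max\{y_j^2,\zeta\}.
\]
The sequence $(y_j)$ is non-increasing, and by \eqref{eqn.start} and \eqref{eqn.gam},
\[
y_0\leq12R^{33JR^2}\epsilon+2R^{-2J}\leq\tfrac12.
\]
Induction on $j$ therefore gives $y_j\leq\max\{2^{-2^j},\zeta\}$. The choice of $J$ ensures that $2^{-2^J}\leq\epsilon$, and so
\[
\delta_k\leq d_{\tau_J}(a_k)\leq y_J\leq\max\{\epsilon,R^{34JR^2}\delta_{k+1}\}.
\]
Starting from $\delta_R\leq R^{34JR^2}\epsilon$ and working downwards, we conclude that $\delta_k\leq R^{34JR^2(R+1)}\epsilon$ for all $k\leq R$. This is less than $2^{R^4}\epsilon$ because $R$ is large.
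\end{proof}

The hypothesis \eqref{eqn.tail} asks only for probabilities of size $\exp(-O(\log^2R))$ when $k=0$, whereas the error in the conclusion can be as small as $2^{R^4-R^7}$. One logarithm is the cost of a squaring and the other is the number of squarings.

\section{Rounding an average}\label{sec.round}

We can now repair an average. Under the hypotheses below $\E U$ itself need only be within $\exp(-\Omega(\log^2R))$ of an integer-valued function.

\begin{proposition}\label{prop.round}
Suppose that $\epsilon$ is admissible and $U$ is a random element of $\cH$ with $\|U\|_{\max}\leq R/2$, all of whose values are $\epsilon$-almost integer-valued. Suppose also that
\[
\P(|U(x)-\E U(x)|\geq r)\leq2R^{-1200Jr^2}\quad\text{for all }x\in X\text{ and }r>0.
\]
Then there is a $2^{3R^4}\epsilon$-almost integer-valued $v\in\cH$ with $\|v-\E U\|\leq R^{-2}$.
\end{proposition}

\begin{proof}
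Let $U'$ be an independent copy of $U$, and put
\[
D:=U-U',\qquad Z:=U-\E U,\qquad F:=U_\Z,\qquad F':=U'_\Z.
\]
Then $\|D\|_{\max},\|Z\|_{\max}\leq R$ and $D_\Z=F-F'$. Moreover
\[
\P\left(|D(x)|\geq k+\tfrac12\right)\leq2\P\left(|Z(x)|\geq\tfrac14(k+1)\right)\leq4R^{-75J(k+1)^2},
\]
so Proposition \ref{prop.sparse} applies. It gives random elements $t_0,\dots,t_{R-1}$ with $\|t_k\|_\wk\leq s_k$ and $\|P_k(D)-t_k\|_\pt\leq2^{R^4}\epsilon$. By Lemma \ref{lem.poly} (1) we then have $\|P_k(F-F')-t_k\|_\pt\leq2^{R^4+1}\epsilon$. Put
\[
T_\theta:=\sum_{k=0}^{R-1}c_k(\theta)t_k\quad\text{and}\quad S_\theta:=1-\cos(\theta(F-F')).
\]
Since $|c_k(\theta)|\leq2^{2k+1}$, $s_k\leq R^{-4J(k+1)}$ and $|F-F'|\leq R$, Lemma \ref{lem.poly} (3) shows that
\begin{equation}\label{eqn.T}
\|T_\theta\|_\wk\leq R^{-4}\quad\text{and}\quad\|S_\theta-T_\theta\|_\pt\leq\epsilon':=2^{2R^4}\epsilon.
\end{equation}
In particular $\|\E T_\theta\|\leq R^{-4}$, and $\|\E[ZT_\theta]\|\leq R^{-3}$ by Lemma \ref{lem.ideal}. We may therefore define
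\begin{equation}\label{eqn.v}
v:=\E U-\frac1{2\pi}\int_0^{2\pi}\frac{\E[ZT_\theta]}{1-\E T_\theta}\,d\theta,
\end{equation}
where the quotient is expanded as a geometric series in $\cH$. The integrand is continuous in $\theta$ and has norm at most $2R^{-3}$, so $\|v-\E U\|\leq R^{-2}$.

It remains to show that $v$ is almost integer-valued. Fix $x\in X$; for the rest of the proof all functions are evaluated at $x$. The trigonometric polynomial $\chi(\theta):=\E e^{i\theta F}$ satisfies
\[
|\chi(\theta)|^2=1-\E S_\theta\geq1-R^{-4}-\epsilon'\geq\tfrac12
\]
by \eqref{eqn.T}. It therefore has a winding number $n\in\Z$ about the origin. Now
\[
\operatorname{Im}(\chi'(\theta)\overline{\chi(\theta)})=\E[F(1-S_\theta)]=(\E F)(1-\E S_\theta)-\E[(F-\E F)S_\theta],
\]
and so
\begin{equation}\label{eqn.wind}
n=\frac1{2\pi}\int_0^{2\pi}\operatorname{Im}\frac{\chi'(\theta)}{\chi(\theta)}\,d\theta
=\E F-\frac1{2\pi}\int_0^{2\pi}\frac{\E[(F-\E F)S_\theta]}{1-\E S_\theta}\,d\theta.
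\end{equation}
We compare \eqref{eqn.v} with \eqref{eqn.wind}. The leading terms differ by at most $\epsilon$. The denominators are both at least $1/2$ and differ by at most $\epsilon'$. The numerator in \eqref{eqn.v} has modulus at most $1$, and the numerators differ by at most
\[
\E|Z(T_\theta-S_\theta)|+\E|(Z-F+\E F)S_\theta|\leq R\epsilon'+4\epsilon.
\]
Altogether $|v(x)-n|\leq\epsilon+4\epsilon'+2(R\epsilon'+4\epsilon)\leq2^{3R^4}\epsilon$, as required.
\end{proof}

\section{From a large family to a decomposition}\label{sec.split}

To apply Proposition \ref{prop.round} we need a distribution with Gaussian tails. The following lemma plays the part of the selection arguments in \cite{gh}, \cite{bghjn} and \cite{car}. Its proof is a standard use of the Gibbs variational principle. We write $\KL(\nu\|\mu):=\sum_i\nu_i\log(\nu_i/\mu_i)$.

\begin{lemma}\label{lem.gibbs}
Suppose that $u_1,\dots,u_N\in\cH$ have norm at most $m$, that $T>0$, and that $\log N>2Tm^2+2\log2$. Then there is a probability distribution $\mu$ on $\{1,\dots,N\}$, with $\mu_i<1/2$ for all $i$, such that the random element $U:i\mapsto u_i$ has
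\[
\P(|U(x)-\E U(x)|\geq r)\leq2e^{-Tr^2}\quad\text{for all }x\in X\text{ and }r>0.
\]
\end{lemma}

\begin{proof}
Write $\mu^0$ for the uniform distribution and $u_\nu:=\sum_i\nu_iu_i$. Choose $\mu$ to maximise
\[
\Psi(\nu):=T\|u_\nu\|^2-\KL(\nu\|\mu^0)
\]
over probability distributions $\nu$. Since $\Psi(\mu)\geq\Psi(\mu^0)\geq0$ we have $\KL(\mu\|\mu^0)\leq Tm^2$. If some $\mu_i$ were at least $1/2$ then the entropy of $\mu$ would be at most $\log2+\frac12\log N$, so that $\KL(\mu\|\mu^0)\geq\frac12\log N-\log2$. This is excluded by hypothesis.

For every $\nu$ we have
\[
\Psi(\nu)\geq2T\langle u_\nu,u_\mu\rangle-T\|u_\mu\|^2-\KL(\nu\|\mu^0),
\]
with equality at $\nu=\mu$. Thus $\mu$ also maximises the right hand side, and so $\mu_i$ is proportional to $\exp(2T\langle u_i,u_\mu\rangle)$. Consequently
\[
\KL(\nu\|\mu^0)-\KL(\mu\|\mu^0)=\KL(\nu\|\mu)+2T\langle u_\nu-u_\mu,u_\mu\rangle,
\]
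whence
\[
0\geq\Psi(\nu)-\Psi(\mu)=T\|u_\nu-u_\mu\|^2-\KL(\nu\|\mu).
\]
Suppose that the event $U(x)-\E U(x)\geq r$ has probability $q>0$, and let $\nu$ be $\mu$ conditioned on it. Then $\|u_\nu-u_\mu\|\geq r$ and $\KL(\nu\|\mu)=\log q^{-1}$, so $q\leq e^{-Tr^2}$. The lower tail is treated in the same way.
\end{proof}

The next result is our replacement for the key lemma of \cite{bghjn}, and its proof has the same outline. The difference is that the number of functions required no longer grows as $\epsilon$ decreases through the admissible range.

\begin{proposition}\label{prop.split}
Suppose that $\epsilon$ is admissible, $m\leq R/2$ and $N\geq N_0$. Suppose that $u_1,\dots,u_N\in\cH$ are $\epsilon$-almost integer-valued, have norm at most $m$, and have distinct roundings, and that at some point $x_0$ these roundings are either all positive or all negative. Then there is an index $i$ and a decomposition $u_i=v+v'$, with $v,v'\in\cH$ both $2^{4R^4}\epsilon$-almost integer-valued, such that
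\[
\|v\|^2+\|v'\|^2\leq m^2+\tfrac1{10}\quad\text{and}\quad\max\{\|v\|^2,\|v'\|^2\}\leq m^2-\tfrac1{10}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem.gibbs} with $T:=1200J\log R$, which is possible since $2Tm^2\leq600JR^2\log R$. Let $U$ be the resulting random element, $U'$ an independent copy, and $\bar u:=\E U$.

We have $\|\bar u\|^2\geq\bar u(x_0)^2\geq1/5$. With probability at least $1/2$ the elements $U$ and $U'$ have different roundings, in which case $\|U-U'\|\geq1-2\epsilon$. Hence
\[
\E\|U-\bar u\|^2=\tfrac12\E\|U-U'\|^2\geq\tfrac15.
\]
Since $\|\bar u\|^2+\E\|U-\bar u\|^2=\E\|U\|^2\leq m^2$, it follows that $\|\bar u\|^2\leq m^2-1/5$, and that there is some $i$ with
\[
\|u_i-\bar u\|^2\leq m^2-\|\bar u\|^2\leq m^2-\tfrac15.
\]
Let $v$ be given by Proposition \ref{prop.round} and put $v':=u_i-v$. Both are $2^{4R^4}\epsilon$-almost integer-valued. As $\|v-\bar u\|\leq R^{-2}$ and $m\leq R/2$, we have
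\[
\|v\|^2\leq\|\bar u\|^2+2/R\quad\text{and}\quad\|v'\|^2\leq\|u_i-\bar u\|^2+2/R.
\]
The result follows since $R\geq40$.
\end{proof}

\section{The proof of the main theorem}\label{sec.pmt}

Throughout this section $R$ is the least integer which is at least $4M$ and at least the absolute constant required above. For integers $0\leq j\leq3R^2$ put
\[
m_j^2:=\frac{R^2}4-\frac j{10}\quad\text{and}\quad\epsilon_j:=2^{-R^7+4R^4j}.
\]
Each $\epsilon_j$ is admissible. We say that $u\in\cH$ is of \emph{generation $j$} if $\|u\|^2\leq m_j^2$ and $u$ is $\epsilon_j$-almost integer-valued. Nothing is of generation $3R^2$, since the bound on $\|u\|^2$ is then negative. Applied to functions of generation $j$, Proposition \ref{prop.split} produces $v$ and $v'$ of generation $j+1$, and $(v+v')_\Z=v_\Z+v'_\Z$ because all the errors are less than $1/3$.

\begin{proof}[Proof of Theorem \ref{thm.main}]
The function $x\mapsto f(x^{-1})$ has the same norm as $f$, so it is enough to prove the theorem with right cosets. Write $f(x)=\langle\pi(x)w,\xi\rangle$ with $\|w\|=1$ and $\|\xi\|\leq M$. Since $f$ is real we may replace the inner product by its real part. Apply Lemma \ref{lem.alg} with $w_x:=\pi(x)w$. Then $f\in\cH$ has $\|f\|\leq2M$, and so is of generation $0$.

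Call a function $G\rightarrow\Z$ \emph{basic} if it is bounded in modulus by $R$ and, for some open subgroup $H$, it is constant on right cosets of $H$ and supported on at most $2N_0$ of them.

\begin{claim*}
If $u$ is of generation $j$ and $u_\Z\neq0$, then $u_\Z$ is a sum of at most $2\|u\|^2-1$ basic functions.
\end{claim*}

We prove this by downward induction on $j$, the case $j=3R^2$ being vacuous. Put
\[
H:=\{g\in G:\lambda_gu_\Z=u_\Z\}.
\]
This subgroup contains every $g$ with $\|\lambda_gu-u\|<1/2$, so it is open by Lemma \ref{lem.alg} (4), and $u_\Z$ is constant on its right cosets. By Lemma \ref{lem.alg} (1) we have $\|u\|^2\geq2(1-\epsilon_j)^2\geq1$. Thus if $u_\Z$ is supported on at most $2N_0$ right cosets of $H$ then it is basic and we are done.

Otherwise there are $N_0$ distinct cosets $Hy_i$ on which $u_\Z$ is non-zero and has the same sign. The translates $u_i(x):=u(y_ix)$ all have norm $\|u\|$. Their roundings are distinct by the definition of $H$, and have the same sign at the identity. Apply Proposition \ref{prop.split} with $m:=\|u\|$, and translate back. We get $u=v+v'$, where $v$ and $v'$ are of generation $j+1$, have norm less than $\|u\|$, and satisfy
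\[
\|v\|^2+\|v'\|^2\leq\|u\|^2+\tfrac1{10}.
\]
If one of $v_\Z$ and $v'_\Z$ is zero then the inductive hypothesis for the other gives the claim. If neither is, then $u_\Z$ is a sum of at most $2\|v\|^2+2\|v'\|^2-2\leq2\|u\|^2-1$ basic functions. The claim is proved.

It follows that $f$ is a sum of at most $8M^2$ basic functions. Each is a signed sum of at most $2RN_0$ indicator functions of cosets of one open subgroup, so
\[
L\leq16M^2RN_0=\exp(O(M^2\log^22M)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.modp}]
Every coset in $\Z/p\Z$ is a point or the whole group. For any constant $c$ the function $1_A-c$ is non-zero at $|A|$ or more points, so $L\geq|A|$ in any representation \eqref{eqn.rep} of $1_A$. Hence $\log|A|=O(M^2\log^22M)$ for $M:=\|1_A\|_{A(\Z/p\Z)}$, which rearranges to give the result.
\end{proof}

For matrices we insert Proposition \ref{prop.split} into the argument of \cite[\S3]{bghjn}.

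\begin{proof}[Proof of Theorem \ref{thm.mat}]
We may take the Hilbert space to be real. Apply Lemma \ref{lem.alg} with $X$ the set of rows, so that the columns of $A$ are elements of $\cH$ of generation $0$. Define $b_{3R^2}:=0$ and $b_j:=2b_{j+1}+4RN_0$. We show by downward induction that if a finite matrix has all its columns of generation $j$, then its rounding is a signed sum of at most $b_j$ blocky matrices.

Repeating a column, or adding a zero column, preserves blockiness. We may therefore assume that the columns have distinct roundings. As long as some row of the rounded matrix has $2N_0$ non-zero entries in the remaining columns, Proposition \ref{prop.split} lets us write one of these columns as a sum of two of generation $j+1$; remove that column. The removed columns contribute at most $2b_{j+1}$ blocky matrices.

In what remains, each row of the rounding has absolute sum at most $2RN_0$. Its positive and negative parts are therefore each a sum of at most $2RN_0$ matrices with entries in $\{0,1\}$ and at most one $1$ in each row. Such matrices are blocky, and the induction is complete. Finally $b_0\leq2^{3R^2}\cdot4RN_0=\exp(O(M^2\log^22M))$.
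\end{proof}

\section{Functions of small rank}\label{sec.rank}

Theorem \ref{thm.rank} is a consequence of the reverse Minkowski theorem of Regev and Stephens-Davidowitz. The determinant of a lattice is its covolume in its own span, and $\det\{0\}=1$.

\begin{theorem}[{\cite[Theorem 1.2]{rs}}]\label{thm.rm}
Suppose that $\Lambda\subset\mathbb{R}^n$ is a lattice all of whose sublattices have determinant at least $1$, and $t:=10(\log n+2)$. Then $\sum_{y\in\Lambda}\exp(-\pi t^2\|y\|^2)\leq3/2$.
\end{theorem}

We apply it on either side of the densest sublattice, which is a term of the canonical filtration of Stuhler and Grayson; see \cite{gra}.

\begin{proof}[Proof of Theorem \ref{thm.rank}]
Write $f(x)=\langle\varrho(x)v,w\rangle$, where $\varrho$ is an orthogonal representation on a real space $V$ and $\|v\|^2,\|w\|^2\leq M$. Projecting onto the span of the orbit of $v$, and then onto that of $w$, we may assume that both orbits span $V$. Since $f(y^{-1}x)=\langle\varrho(x)v,\varrho(y)w\rangle$, we then have $\dim V=n$. The additive group $\Lambda$ generated by the orbit of $v$ has integer inner products with the orbit of $w$. It is therefore a $G$-invariant lattice of full rank, and $w$ lies in the dual lattice.

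Only finitely many sublattices of $\Lambda$ have determinant at most $1$, so there is a least determinant. The standard inequality
\[
\det(\Lambda'\cap\Lambda'')\det(\Lambda'+\Lambda'')\leq\det\Lambda'\det\Lambda''
\]
shows that the sum $\Lambda_1$ of all the sublattices attaining it also attains it. This lattice is primitive and $G$-invariant, so the orthogonal projection $\Pi$ onto its span commutes with $\varrho$.

Every sublattice of $(I-\Pi)\Lambda$ has determinant $\det\Lambda'/\det\Lambda_1$ for some $\Lambda_1\subset\Lambda'\subset\Lambda$. Every primitive sublattice of the dual $\Lambda_1^*$, taken in the span of $\Lambda_1$, is the annihilator of a primitive $\Lambda'\subset\Lambda_1$, and has determinant $\det\Lambda'/\det\Lambda_1$. All these ratios are at least $1$, so Theorem \ref{thm.rm} applies to both $(I-\Pi)\Lambda$ and $\Lambda_1^*$. Each of them therefore has at most $N:=\frac32\exp(\pi t^2M)$ points of norm at most $\sqrt M$.

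Now $(I-\Pi)v\in(I-\Pi)\Lambda$ and $\Pi w\in\Lambda_1^*$, so their stabilisers $H$ and $K$ have index at most $N$. The identity
\[
f(x)=\langle\varrho(x)(I-\Pi)v,w\rangle+\langle v,\varrho(x)^{-1}\Pi w\rangle
\]
shows that $f$ is constant on each set $xH\cap Kx=x(H\cap x^{-1}Kx)$. These cosets partition $G$ and there are at most $N^2$ of them. Since $\|f\|_\infty\leq M$ we may take $L\leq MN^2$.
\end{proof}

\section{Concluding remarks}\label{sec.con}

We expect that $L\leq\exp(M^{1+o(1)})$ in general, and perhaps even $L\leq\exp(O(M))$. Theorem \ref{thm.rank} confirms the former when $\log n=M^{o(1)}$, but otherwise the gap between the exponents $1$ and $2$ remains. Any fixed improvement on the exponent $2$ would improve the exponent $1/2$ in Corollary \ref{cor.modp}.

The factor $M^2$ now enters at one place, namely the entropy spent in Lemma \ref{lem.gibbs}, and there it is necessary. To see this, let $G$ be the symmetric group on $2d$ points and let $f$ be the indicator function of $\{g:g(1)\leq d\}$. The permutation representation shows that $\|f\|_{A(G)}\leq\sqrt d$. The left translates of $f$ correspond to the $d$-element subsets of $\{1,\dots,2d\}$. A distribution on these subsets which decides the membership of each point with probability at least $9/10$ has entropy at most $0.66d$, whereas $\log\binom{2d}d=(2\log2-o(1))d$.

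Of course this $f$ is a sum of only $d$ cosets, as one sees at once from its right translates. A proof of the linear exponent will presumably have to use translation on both sides together, as \S\ref{sec.rank} does.

\end{document}
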